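\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\len}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title[Minimal groups with measurable fundamental domains]
{Minimal groups of $C^{1+\mathrm{bv}}$-diffeomorphisms of the circle
with measurable fundamental domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 37C85; secondary 37E10, 37A40, 57R30.}
\keywords{group action, minimality, ergodicity, bounded variation,
exceptional minimal set}

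\begin{abstract}
We construct two circle diffeomorphisms with absolutely continuous
derivatives which generate a minimal group with a measurable fundamental
domain. Thus the ergodicity conjecture of Ghys and Sullivan is false in
Denjoy's class $C^{1+\mathrm{bv}}$. So are the conjectures that an
exceptional minimal set is null and has finitely many orbits of gaps.
Minimal finitely generated groups with a measurable fundamental domain and
with second derivatives in $L\log^\theta L$ exist if and only if $\theta<1$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable group of orientation preserving diffeomorphisms of
$S^1=\R/\Z$. It is {\em minimal} if all its orbits are dense, and
{\em ergodic} if every invariant Borel set has Lebesgue measure $0$ or $1$.
For one diffeomorphism without periodic points, both properties follow from
the same hypothesis, that the derivative has bounded variation. Minimality is
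the theorem of Denjoy \cite{D}. Ergodicity is due to Herman \cite{H} and
Katok (Section 12.7 of \cite{KH}).

Ghys and Sullivan asked whether every minimal finitely generated group of
$C^2$-diffeomorphisms is ergodic. Two companion problems, due to them and to
Hector, concern an {\em exceptional minimal set} of such a group, that is, a
minimal invariant Cantor set. Is it null, and do its gaps form finitely many
orbits? These are Questions 17, 14 and 15 of \cite{N2}. Affirmative answers
have been obtained under expansion hypotheses \cite{N1,DKN1}, for large
classes of real analytic groups \cite{DKN2,A}, and for Thompson's group
\cite{Cz}.

On the negative side, Oliveira and da Rocha \cite{OR} found a minimal
nonergodic $C^1$-diffeomorphism, and Kodama and Matsumoto \cite{KM} found one
with a measurable fundamental domain for each irrational rotation number.
Further examples are discussed in Section 2.1 of \cite{DKN1}. As far as we
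know, every previous example either has derivatives of unbounded variation or
is not finitely generated. We show that bounded variation, which is enough
for one generator, is not enough for two.

A Borel set is a {\em measurable fundamental domain} of $G$ if it meets each
orbit at most once and the union of its translates is conull. For one
diffeomorphism without periodic points this is the notion of \cite{KM}. When
such a set exists, the ergodic components are single orbits. For
$\theta\geq0$, let $\D_\theta$ be the group of orientation preserving
$C^1$-diffeomorphisms $g$ such that $Dg$ is absolutely continuous and
$$\int_{S^1}\abs{D^2g}\log^\theta(e+\abs{D^2g})\,dx<\infty .$$
Each $\D_\theta$ lies between the classes $C^2$ and $C^{1+\mathrm{bv}}$.

\begin{theorem}\label{main}
For every $0\leq\theta<1$, some two elements of $\D_\theta$ generate a minimal
group which has a measurable fundamental domain.
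\end{theorem}

\begin{theorem}\label{exc}
For every $0\leq\theta<1$, some two elements of $\D_\theta$ generate a group
with an exceptional minimal set of positive Lebesgue measure whose gaps form
infinitely many orbits.
\end{theorem}

Suspending these actions over a surface of genus two gives codimension one
foliations of closed $3$-manifolds with the corresponding properties. The
range of $\theta$ in Theorem \ref{main} is optimal.

\begin{theorem}\label{sharp}
If a finitely generated subgroup of $\D_1$ is minimal, then every Borel set
which meets each orbit at most once is null.
\end{theorem}

Theorem \ref{sharp} is a variant of Sullivan's theorem that minimal finitely
generated $C^2$ actions are conservative (see \cite{DKN1}), and its proof
adapts the distortion argument of Schwartz \cite{Sc}. We do not prove
ergodicity in $\D_1$ or in $C^2$. Note also that points have nontrivial
stabilizers in our examples. We do not know whether the action in Theorem
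\ref{main} can be made essentially free.

The general plan is taken from \cite{KM}: start with a Cantor set meeting each
orbit at most once, prescribe a Radon--Nikodym cocycle which is summable along
these orbits, and use the resulting measure as a coordinate. Our model is an
infinite Klein combination which fills the gaps of a Cantor set, like
Sullivan's infinitely generated example described in \cite{DKN1}. Infinitely
many of its generators are then stored in one, on disjoint small intervals.
This device is familiar from the study of distortion elements \cite{CF,Av}.
It can be used here because of Lemma \ref{jump}, which gives a long word a
large prescribed distortion through a perturbation of very small variation.

Sections \ref{model}--\ref{coord} prove Theorem \ref{main}, and Section
\ref{last} proves the other two theorems.

\section{A fundamental set for a group of Lipschitz homeomorphisms}
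\label{model}

\subsection{The generators}

Four points cut $S^1$ into open arcs $R_1,J,R_1',J'$, in this cyclic order.
Let $b$ be a piecewise linear homeomorphism which is the identity outside
$J\cup J'$ and moves every point of $J\cup J'$ in the positive direction.
Choose open intervals $U^+$ and $U^-$ whose closures lie in $J$ and $J'$
respectively and are disjoint from their images under $b$. Choose closed
intervals $A^\pm\subset U^\pm$.

Let $a$ be the orientation preserving homeomorphism which maps the closure of
$S^1\setminus A^-$ affinely onto $A^+$ and is affine on $A^-$. It contracts
$S^1\setminus A^-$ towards a fixed point $\alpha$ in the interior of $A^+$.
The closure $I$ of $R_1\cup J$ is regarded as an ordered interval. It contains
$A^+$ in its interior and is disjoint from $U^-$.

Fix a Cantor set $C\subset U^-\setminus A^-$ which has positive Lebesgue
measure on each side of $A^-$. Choose one nondegenerate closed interval in
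each component of $U^-\setminus(A^-\cup C)$, and call these intervals
$H_1,H_2,\dots$. Write $R_1=(r_1^-,r_1^+)$, choose inductively
$$r_n^-<r_{n+1}^-<r_{n+1}^+<t_n<r_n^+,$$
and put $R_{n+1}=(r_{n+1}^-,r_{n+1}^+)$ and $R'_{n+1}=(t_n,r_n^+)$. For
$n\geq0$ the set
$$Y_n=\bigl(U^-\setminus(A^-\cup H_1\cup\dots\cup H_n)\bigr)
\cup R_{n+1}\cup R'_{n+1}$$
is a finite union of open intervals and contains $C$.

For $n\geq1$ define points $x_0<\dots<x_7$ of $I$, depending on $n$, by
\begin{equation}\label{X}
\begin{aligned}
(x_0,x_1]&=(r_{n+1}^+,t_n], &\qquad [x_2,x_3]&=aH_n,\\
(x_4,x_5)&=baR_n', & (x_6,x_7)&=b^2a\,(r_n^-,r_{n+1}^-).
\end{aligned}
\end{equation}
These intervals lie in $R_1$, $A^+$, $bA^+$ and $b^2A^+$ respectively. Denote
their union by $X_n$, and put
$$S_n=(x_0,x_7),\qquad
P_n=S_n\setminus X_n=(x_1,x_2)\cup(x_3,x_4]\cup[x_5,x_6].$$
Let $f_n$ be the homeomorphism which is the identity outside $S_n$, satisfies
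$$f_n(x_1)=x_4,\qquad f_n(x_2)=x_5,\qquad f_n(x_3)=x_6,$$
and is affine on the components of $S_n\setminus\{x_1,x_2,x_3\}$. It moves
every point of $S_n$ to the right. The set $P_n$ is obtained from the
fundamental interval $(x_1,x_4]$ by replacing $[x_2,x_3]$ with its image.
Hence it meets each orbit of $f_n$ in $S_n$ exactly once, and
\begin{equation}\label{PX}
f_n^kP_n\subset X_n\qquad(k\neq0).
\end{equation}

Let $\Gamma_n$ be the free group on the letters $a,b,f_1,\dots,f_n$, with word
length $\abs\gamma$, and let $\Gamma=\bigcup_n\Gamma_n$. These groups act on
$S^1$ by bi-Lipschitz homeomorphisms.

\subsection{The orbits of $C$ are trees}

The {\em domains} of $a^{\pm1}$, $b^{\pm1}$ and $f_n^{\pm1}$ are by definition
$S^1$, $J\cup J'$ and $S_n$. Each letter preserves its domain and is the
identity outside it. An element $\gamma\in\Gamma$ is {\em active at $x$} if,
when its reduced word is applied to $x$ letter by letter, each letter is
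applied to a point of its domain. A set $Y$ is {\em $n$-free} if
$\gamma x\notin Y$ whenever $x\in Y$ and $\gamma\in\Gamma_n\setminus\{1\}$ is
active at $x$.

Join $x$ to $sx$ by an edge for each generator $s$ of $\Gamma_n$ and each $x$
in its domain. The components of this graph are the $\Gamma_n$-orbits, and the
active words are the paths without backtracking. So $Y$ is $n$-free if and
only if every component meeting $Y$ is a tree with just one point in $Y$. In
particular an $n$-free set misses $\Gamma_n\alpha$, since there is a loop at
$\alpha$.

\begin{lemma}\label{free}
The set $Y_n$ is $n$-free. For $n\geq1$, the sets $Y_n$ and $X_n$ are disjoint
and their union is $(n-1)$-free. Moreover, if the reduced word
\begin{equation}\label{word}
\gamma=\gamma_df_n^{k_d}\cdots\gamma_1f_n^{k_1}\gamma_0
\qquad(\gamma_i\in\Gamma_{n-1},\ k_i\neq0)
\end{equation}
is active at $x\in Y_n$, then each $f_n^{k_i}$ is applied to a point of $P_n$
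and carries it into $X_n$.
\end{lemma}

\begin{proof}
Apply an active word of $\Gamma_0$ to a point of $Y_0$. Inductively, after
each maximal power of $a$ we are in $A^+\cup A^-$, and after each maximal
power of $b$ we are in $(J\cup J')\setminus(U^+\cup U^-)$. Neither set meets
$Y_0$, so $Y_0$ is $0$-free.

Suppose that $Y_{n-1}$ is $(n-1)$-free. The set $Y_n$ and the four intervals
(\ref{X}) are $\Gamma_0$-translates of five disjoint subsets of $Y_{n-1}$.
This gives the second assertion. Therefore $\gamma_0x\notin X_n$ in
(\ref{word}), and a nontrivial $\gamma_i$ which is active at a point of $X_n$
carries it outside $Y_n\cup X_n$. With (\ref{PX}), this proves the last
assertion by induction on $i$. It also shows that $\gamma x\notin Y_n$ unless
$\gamma=1$.
\end{proof}

Consequently each point of $\Gamma C$ is uniquely of the form $\gamma x$, with
$x\in C$ and $\gamma$ active at $x$. In particular $C$ meets each
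$\Gamma$-orbit at most once.

\subsection{Approximation by the orbit of $\alpha$}

Here $n$ is fixed, and $K$ denotes positive constants which may depend on $n$
and may change from line to line. One side of a point $y$ is
{\em $n$-accessible} if there is $K$ such that, for every $0<\delta<1/2$, the
interval of length $\delta$ adjacent to $y$ on that side contains $vI$ for
some $v\in\Gamma_n$ with $\abs v\leq K\log(1/\delta)$. This property is
preserved by $\Gamma_n$.

\begin{lemma}\label{access}
{\rm(1)} Both sides of $\alpha$, and the outer sides of the endpoints of
$R_{n+1}$ and $R_{n+1}'$, are $n$-accessible.

{\rm(2)} If a side of $y$ is $n$-accessible, there is $K$ such that for all
$\gamma\in\Gamma_n$ the set $\gamma Y_n$ misses the closed interval of length
$e^{-K(1+\abs\gamma)}$ adjacent to $y$ on that side.
\end{lemma}

\begin{proof}
(1) For $\alpha$, use the intervals $a^kb^{\pm1}aI$. Each of $J$, $J'$, $S_n$
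contains $aI$ or $a^{-1}baI$. The iterates of this interval under $b$ or $f_n$
tend to the two ends exponentially fast, because these maps are piecewise
linear. So the ends of $J,J'$ are $0$-accessible from inside, and those of
$S_n$ are $n$-accessible from inside. This settles the case $n=0$ and, by
(\ref{X}), the endpoints of $R_{n+1}$. The left endpoint $t_n=f_n^{-1}x_4$ of
$R_{n+1}'$ is a translate of the left endpoint of $R_n'$, and its right
endpoint is that of $R_n$. We conclude by induction.

(2) The components of $\gamma Y_n$ are longer than
$\delta=e^{-K(1+\abs\gamma)}$ for some $K$. Take $v$ as in the definition for
this $\delta$. Since $\alpha$ is interior to $I$, the distance from $y$ to
$v\alpha$ lies between $e^{-K'(1+\abs\gamma)}$ and $\delta$, for another
constant $K'$. Both $y$ and $v\alpha$ are in the closure of $\Gamma_n\alpha$,
which misses the open set $\gamma Y_n$. No component of $\gamma Y_n$ fits
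between them.
\end{proof}

Call a set $\Sigma$ {\em $n$-remote} if there is $K$ such that
$$\dist(\alpha,\gamma\Sigma)\geq e^{-K(1+\abs\gamma)}
\qquad(\gamma\in\Gamma_n).$$
Subsets, closures, finite unions and $\Gamma_n$-translates of $n$-remote sets
are $n$-remote. By Lemma \ref{access} the set $Y_n$ is $n$-remote, and so is
$C$. We shall need the triples
\begin{equation}\label{triples}
(s,S,C')=(b,J,aC),\quad(b,J',C),\quad(f_j,S_j,aC)\quad(j\geq1).
\end{equation}
For each of them, the convex hulls in $S$ of the sets $s^kC'$ $(k\in\Z)$ are
disjoint and arranged in increasing order.

\begin{lemma}\label{remote}
For each triple {\rm(\ref{triples})} with $s\in\Gamma_n$, the set
$\bigcup_ks^kC'$ is $n$-remote.
\end{lemma}

\begin{proof}
First, $\partial Y_{j-1}\subset\Gamma_j\,\partial Y_j$. Only $r_j^-$ and the
endpoints of $R_j'$ need checking. They are translates of $x_6,x_4,x_5$, hence
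of $x_3,x_1,x_2$, hence of $t_j$ or of an endpoint of $H_j$. Now the endpoints
of $J$ and $J'$ lie in $\partial Y_0$, and those of $S_j$ lie in
$\Gamma_0\,\partial Y_j$. So the finite set $\partial S$ lies in
$\Gamma_n\,\partial Y_n$ and is $n$-remote.

The sets $s^kC'$ approach $\partial S$ exponentially fast. If $K_1$ is large
and $\abs k\geq K_1(1+\abs\gamma)$, it follows that
$\dist(\alpha,\gamma s^kC')\geq\frac12\dist(\alpha,\gamma\,\partial S)$. For
the other $k$ we have $\abs{\gamma s^k}\leq(K_1+1)(1+\abs\gamma)$, and we use
that $C'$ is $n$-remote.
\end{proof}

\section{Make it finitely generated}

\subsection{What is needed?}

Fix $\theta\in[0,1)$ and $0<\eps<1-\theta$. We are going to choose
$w_n\in\Gamma_{n-1}$ so that the maps
$$c_n=w_nf_nw_n^{-1}$$
have disjoint supports and can be merged into one homeomorphism. The elements
$a,b,c_1,\dots,c_n$ form a second free basis of $\Gamma_n$. Write $\len\gamma$
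for the word length in this basis. It is comparable to $\abs\gamma$ on each
$\Gamma_n$. The word ``active'' always refers to the first basis.

The logarithms of the future derivatives form a {\em cocycle}, that is, a
family of continuous functions $\phi_\gamma$ with
$\phi_{\gamma\gamma'}=\phi_\gamma\circ\gamma'+\phi_{\gamma'}$. It can be
prescribed freely on a basis. We need the weights $\exp\phi_\gamma(x)$ to be
summable along the orbit of each $x\in C$, and the functions $\phi_{c_n}$ to
have summable variations. These demands conflict: a nearly constant
$\phi_{c_n}$ gives nearly the same weight to many points of an orbit of $c_n$.
We compensate by making $w_n$ contract most of $P_n$ far more than $X_n$.

Regularity is measured as follows. Let $\nu$ be the normalized Lebesgue
measure on $C$, and put $\nu_\gamma=\gamma_*\nu$. A continuous function $\xi$
{\em costs at most $t$} if its distributional derivative can be written as
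$$d\xi=\sum_\gamma t_\gamma\nu_\gamma\quad\text{with}\quad
\sum_\gamma\abs{t_\gamma}(1+\len\gamma)^\theta\leq t .$$
Then the total variation of $\xi$ is at most $t$.

\subsection{Construction step I: the shape of the cocycle}

Put $\beta_0=0$ and $\beta_{\pm k}=\mp k^{\eps-1}$ for $k\geq1$. Since
$\eps+\theta<1$,
\begin{equation}\label{beta}
\sum_{k\in\Z}\abs{\beta_{k+1}-\beta_k}(1+\abs k)^\theta<\infty.
\end{equation}
Consider a triple (\ref{triples}) and a number $0<\eta\leq1$. Let $\nu'$ be
$\nu$ if $C'=C$ and $\nu_a$ if $C'=aC$. Let $\chi$ be the continuous function
which vanishes outside $S$ and satisfies
\begin{equation}\label{chi}
d\chi=\eta\sum_{k\in\Z}(\beta_{k+1}-\beta_k)\,s^k_*\nu' .
\end{equation}
It equals $\eta\beta_k$ between $s^{k-1}C'$ and $s^kC'$, and
$\abs\chi\leq\eta$. For $k>0$ put
$$\chi^{(k)}=\sum_{j=0}^{k-1}\chi\circ s^j,\qquad
\chi^{(-k)}=-\sum_{j=1}^{k}\chi\circ s^{-j}.$$
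Given a compact subset of $S$, there is $j_0$ such that
$\pm\chi(s^{\pm j}z)\leq-\eta(j+j_0)^{\eps-1}$ for all $j>j_0$ and all $z$ in
that subset. Since $\sum_{j=1}^kj^{\eps-1}\geq k^\eps$, for these $z$ we get
\begin{equation}\label{birk}
\chi^{(k)}(z)\leq K-\eta\abs k^\eps\qquad(k\neq0),
\end{equation}
with $K$ independent of $\eta$, $k$ and $z$.

Let $\chi_0$ be the sum of the two functions obtained from $J$ and $J'$ with
$\eta=1$. For $n\geq1$, let $\chi_n$ be the function obtained from $S_n$ with
a number $\eta=\eta_n$ to be chosen. For a continuous function $\psi$, define
the cocycle $\phi^\psi$ by
$$\phi^\psi_a=\psi,\qquad\phi^\psi_b=\chi_0,\qquad
\phi^\psi_{c_n}=\chi_n\circ w_n^{-1}.$$
The last two do not depend on $\psi$, and we write them $\phi_b$ and
$\phi_{c_n}$. From $w_nf_n^k=c_n^kw_n$ we obtain
\begin{equation}\label{conj}
\phi^\psi_{f_n^k}=\chi_n^{(k)}+\phi^\psi_{w_n}-\phi^\psi_{w_n}\circ f_n^k .
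\end{equation}
In particular $\phi^\psi_s$ vanishes outside the domain of $s$, for each of the
letters $s=a,b,f_n$.

For a large number $L$, take a continuous function
$\psi_0\colon S^1\to[-L,L]$ which equals $L$ on $A^-$ and $-L$ outside $U^-$,
and such that $d\psi_0$ has bounded density with respect to $\nu$. This is
possible because $C$ has positive measure on both sides of $A^-$. Call a
positive function $p$ on $\Gamma_n$ {\em rapidly decreasing} if
$\sum_\gamma p(\gamma)\exp(\zeta\abs\gamma^\eps)<\infty$ for some $\zeta>0$.

\begin{proposition}\label{ind}
One can choose $L$, and for $n\geq1$ the elements $w_n$, the numbers $\eta_n$,
continuous functions $\psi_n$ and numbers $\delta_n>0$, with the following
properties. Here $\delta_0=1$, and $\mathcal B_n$ is the closed ball in
$C(S^1)$ with center $\psi_n$ and radius $\delta_n$. For $n\geq0$:
\begin{itemize}
\item[$(A_n)$] There is a rapidly decreasing function $p_n$ on $\Gamma_n$ such
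that $\exp\phi^\psi_\gamma(x)\leq p_n(\gamma)$ whenever $\psi\in\mathcal B_n$,
$x\in Y_n$ and $\gamma\in\Gamma_n$ is active at $x$.
\end{itemize}
For $n\geq1$:
\begin{itemize}
\item[$(B_n)$] For $\psi\in\mathcal B_n$ and $x\in C$, the sum of
$\exp\phi^\psi_\gamma(x)$ over the $\gamma\in\Gamma_n\setminus\Gamma_{n-1}$
active at $x$ is at most $2^{-n}$.
\item[$(C_n)$] $\mathcal B_n\subset\mathcal B_{n-1}$, $\psi_n=-L$ on $A^+$, and
$d(\psi_n-\psi_{n-1})$ is a finite linear combination of measures $\nu_\gamma$
with $\gamma\in\Gamma_{n-1}$. Each of $\psi_n-\psi_{n-1}$ and $\phi_{c_n}$
costs at most $2^{-n}$.
\item[$(D_n)$] The interval $w_nI$ lies in the $2^{-n}$-neighbourhood of
$\alpha$, does not contain $\alpha$, and misses $w_jI$ for $1\leq j<n$.
\end{itemize}
\end{proposition}

Let us check $(A_0)$, following an active word from $x\in Y_0$ as in the proof
of Lemma \ref{free}. Each maximal power $b^k$ is applied to a point of
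$U^+\cup U^-$, so by (\ref{birk}) it contributes at most $K-\abs k^\eps$ to
$\phi^\psi_\gamma(x)$. Each letter $a^{-1}$ carries the point into $A^-$ and
contributes at most $1-L$. Each letter $a$ is applied outside $U^-$ and
contributes at most $1-L$, except possibly the first letter applied, which
contributes at most $1+L$. Let $p_0(\gamma)$ be $e^{2L}$ times the product of
the factors $e^{K-\abs k^\eps}$ and $e^{(1-L)\abs k}$ over the maximal powers
$b^k$ and $a^k$ in $\gamma$. These powers alternate, and $t\mapsto t^\eps$ is
subadditive. So $p_0$ is rapidly decreasing, with $\zeta=1/2$, as soon as
$$\sum_{k\neq0}e^{K-\abs k^\eps/2}\cdot\sum_{k\neq0}e^{(3/2-L)\abs k}<1 .$$
We fix such an $L$.

\subsection{Construction step II: a large jump at a small cost}

Fix $n\geq1$ and suppose that the stages before $n$ are complete. Until the
end of this section, constants $K$ may depend on $n$ and on those stages, but
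not on the parameters $T$ and $M$ below. In this subsection all group elements
belong to $\Gamma_{n-1}$ and are written in the second basis.

A pair $(\psi,u)$ of a continuous function and a group element has
{\em size at most $T$} if $\psi=-L$ on $A^+$, $uI\subset A^+$,
$\len u\leq T$, and $d(\psi-\psi_{n-1})$ is a linear combination of measures
$\nu_\gamma$ with $\len\gamma\leq T$. Fix an integer
$\Delta\geq3/(1-\theta)$. We write $\osc_I$ for $\sup_I-\inf_I$.

\begin{lemma}\label{jump}
The following holds for all large integers $T$. Let $(\psi,u)$ have size at
most $T$, let $\abs M\leq T$, and let $Z\subset I$ be a closed interval which
contains $vI$ for some $v$ with $\len v\leq T$. Then there are a pair
$(\psi',u')$ of size at most $T^{\Delta+2}$ and a monotone function $\sigma$
on $I$, equal to $0$ on the left of $Z$ and to $M$ on the right of $Z$, such
that $\psi'-\psi$ costs at most $1/T$, $u'I\subset uZ$, and
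$$\osc_I\bigl(\phi^{\psi'}_{u'}-\phi^\psi_u-\sigma\bigr)\leq1 .$$
\end{lemma}

\begin{proof}
We shall find an element $g$ which maps $uI$ into $uZ$ without distortion, and
put a small step of $\psi$ in a place which every iterate of $g$ visits once.

{\em The place of the step.} Apply the letters of $uv$ one at a time to the
interval $a^jI$. Counting $a^jI$ itself, we get at most $2T+1$ intervals, each
of length at most $e^{KT}\Leb(a^jI)$. The $2T+2$ intervals $b^iA^+$
$(1\leq i\leq2T+2)$ are at mutual distances at least $e^{-KT}$. For a suitable
$1\leq j\leq KT$, each of the former intervals therefore meets at most one of
the latter. So some $W=b^iA^+$ meets none of the former. Put
$\tau=uva^jb^i$. Then $\len\tau\leq KT$ and
$\tau A^+\subset uvI\subset uZ$. Since $W$ misses $A^+$ and $aW\subset A^+$,
every continuous $\xi$ supported in $W$ satisfies
\begin{equation}\label{once}
\phi^{\psi+\xi}_\tau=\phi^\psi_\tau+\xi\circ b^i\quad\text{on }A^+ .
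\end{equation}

{\em Removing the distortion.} Let $\Sigma$ be the union of $C$ and the
supports of $d\psi_{n-1}$, $d\phi_b$, $d\phi_{c_1},\dots,d\phi_{c_{n-1}}$. This
set does not depend on $T$, and it is $(n-1)$-remote by Lemma \ref{remote}. By
the cocycle identity and the bound on the size, $d\phi^\psi_\tau$ is supported
in the union of the sets $\gamma\Sigma$ with $\len\gamma\leq KT$. These are at
distance at least $e^{-KT}$ from $\alpha$. So there is $1\leq N\leq KT$ such
that $\phi^\psi_\tau$ is constant on $a^NI$. The compact set $abaC\subset A^+$
lies to the right of $\alpha$, and we may assume that it lies to the right of
$a^NI$. Put $g=\tau a^N$. Then
\begin{equation}\label{nest}
gA^+\subset uZ\subset uI\subset A^+ .
\end{equation}
As $\psi+\xi=-L$ on $A^+$, formula (\ref{once}) gives
\begin{equation}\label{g}
\phi^{\psi+\xi}_g=\xi\circ b^ia^N+\mathrm{const}\quad\text{on }A^+ .
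\end{equation}

{\em Repeating the step.} Put $m=T^\Delta$ and
$$u'=g^mu,\qquad\gamma_1=b^ia^Nu'a,\qquad\gamma_2=b^iaba.$$
Then $\gamma_1C\subset b^ia^Nu'I\subset b^ia^NI\subset W$, and $\gamma_2C$ lies
in $W$ to the right of $b^ia^NI$. Let $\xi$ be the function supported in $W$
with
$$d\xi=\frac Mm(\nu_{\gamma_1}-\nu_{\gamma_2}),$$
and put
$$\psi'=\psi+\xi,\qquad\sigma=\sum_{k=0}^{m-1}\xi\circ b^ia^Ng^ku .$$
By (\ref{nest}) we have $u'I\subset g^kuZ$ for $0\leq k<m$. So each term of
$\sigma$ is monotone on $I$, in the direction given by the sign of $M$. It
equals $0$ on the left of $Z$ and $M/m$ on the right of $Z$. By (\ref{g}),
$$\phi^{\psi'}_{u'}=\phi^{\psi'}_u+\sigma+\mathrm{const}\quad\text{on }I,$$
while $\abs{\phi^{\psi'}_u-\phi^\psi_u}\leq\len u\abs M/m\leq1/T$.

Finally $\len{u'}$, $\len{\gamma_1}$ and $\len{\gamma_2}$ are at most
$KT^{\Delta+1}$. For large $T$ this bounds the size as required, and $\xi$
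costs at most
$$KT^{1-\Delta}\,T^{\theta(\Delta+1)}\leq KT^{\theta-2}\leq1/T. \qedhere$$
\end{proof}

\subsection{Construction step III: the induction}

We now carry out stage $n$ of Proposition \ref{ind}. Write $f=f_n$.

Each $x\in Y_n\cup X_n$ is of the form $gy$, where $y\in Y_{n-1}$ and
$g\in\{1,a,ba,b^2a\}$ is active at $y$. If $\gamma\in\Gamma_{n-1}$ is active at
$x$, then $\gamma g$ is active at $y$, and
$\phi^\psi_\gamma(x)=\phi^\psi_{\gamma g}(y)-\phi^\psi_g(y)$. Hence, by
$(A_{n-1})$, the rapidly decreasing function
$p(\gamma)=K\sum_gp_{n-1}(\gamma g)$ on $\Gamma_{n-1}$ satisfies
\begin{equation}\label{p}
\exp\phi^\psi_\gamma(x)\leq p(\gamma)\qquad
(\psi\in\mathcal B_{n-1},\ x\in Y_n\cup X_n,\ \gamma\text{ active at }x).
\end{equation}
Everything else will depend on one large parameter $M$.

\smallskip
{\em The places of the jumps.} By Lemma \ref{access} (1), the right side of
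$r_n^+$, the left side of $x_4$, the right side of $x_5$ and the left side of
$x_6$ are $(n-1)$-accessible. Let $Z_1,\dots,Z_4$ be the closed intervals of
length $\exp(-KM^{2/\eps})$ adjacent to these points on these sides. For large
$M$ they are disjoint, lie in $P_n$ in this order, and miss $A^+$. Put
$$Z^*=(x_1,r_n^+)\cup Z_1\cup Z_2\cup Z_3\cup Z_4 .$$
If the constant in their length is large enough, then
\begin{equation}\label{miss}
\gamma(C\cup X_n)\cap Z^*=\emptyset\qquad
(\gamma\in\Gamma_{n-1},\ \abs\gamma\leq M^{2/\eps}).
\end{equation}
For the $Z_i$ this follows from Lemma \ref{access} (2). The remaining interval
$(x_1,r_n^+)$ is $R'_{n+1}\subset Y_n\setminus C$, which misses
$\Gamma_{n-1}(C\cup X_n)$ by Lemma \ref{free}. Also, each $Z_i$ contains an
interval $v_iI$ with $v_i\in\Gamma_{n-1}$ and $\len{v_i}\leq KM^{2/\eps}$.

\smallskip
{\em The choice of $w_n$.} Start with the pair $(\psi_{n-1},a)$ and apply Lemma
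\ref{jump} four times, to $Z_1,Z_2,Z_3,Z_4$ with the jumps $-M,M,-2M,2M$. Begin
with $T=\lceil KM^{2/\eps}\rceil\geq2M$, and raise $T$ to the power $\Delta+2$
each time. We obtain a pair $(\psi_n,u)$ of size at most $M^K$, such that
$\psi_n-\psi_{n-1}$ costs at most $2/M$. Moreover $uI\subset aZ_1$, so
$\alpha\notin uI$. Put $w_n=a^{N_0}u$, where $N_0$ is independent of $M$ and so
large that $(D_n)$ holds.

Let $\Theta$ be the sum of the four functions $\sigma$. It is nowhere positive,
and
$$\Theta=\begin{cases}
0&\text{on }X_n\setminus[x_2,x_3],\\
-M&\text{on }(x_1,x_4]\setminus Z^*,\text{ which contains }[x_2,x_3],\\
-2M&\text{on }[x_5,x_6]\setminus Z^* .
\end{cases}$$
Since $\psi_0$ is constant on $I$, we have $\osc_I\psi_{n-1}\leq2$. Also
$\phi^{\psi_n}_{w_n}=\phi^{\psi_n}_u-N_0L$ on $I$. Hence
$\osc_I(\phi^{\psi_n}_{w_n}-\Theta)\leq6$. For large $M$ we have
$\sup\abs{\psi_n-\psi_{n-1}}\leq2/M<\delta_{n-1}$. So we can choose $\delta_n$,
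depending on $M$, such that $\mathcal B_n\subset\mathcal B_{n-1}$ and
\begin{equation}\label{profile}
\osc_I(\phi^\psi_{w_n}-\Theta)\leq7\qquad(\psi\in\mathcal B_n).
\end{equation}

Put $\eta_n=e^{-\eps M/2}$. By (\ref{chi}),
$$d\phi_{c_n}=\eta_n\sum_k(\beta_{k+1}-\beta_k)\,\nu_{c_n^kw_na}.$$
By (\ref{beta}), the function $\phi_{c_n}$ costs at most
$K\eta_n(2+\len{w_n})^\theta$. This tends to $0$ as $M\to\infty$, because
$\len{w_n}$ grows at most polynomially in $M$. So $(C_n)$ holds for large $M$.

\smallskip
{\em Summability.} Let $\psi\in\mathcal B_n$, $z\in P_n$ and $k\neq0$. Then
$f^kz\in X_n$, and $f^kz\in[x_2,x_3]$ only if $z\in[x_5,x_6]$. Therefore
$\Theta(z)-\Theta(f^kz)$ is at most $-M$ if $z\notin Z^*$, and at most $M$ in
any case. By (\ref{birk}), (\ref{conj}) and (\ref{profile}),
\begin{equation}\label{f}
\exp\phi^\psi_{f^k}(z)\leq
\begin{cases}q(k)e^{-M}&(z\notin Z^*),\\ q(k)e^{M}&(z\in Z^*),\end{cases}
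\end{equation}
where $q(k)=K\exp(-\eta_n\abs k^\eps)$. Comparison with an integral gives
$\sum_{k\neq0}q(k)\leq K\eta_n^{-1/\eps}=Ke^{M/2}$.

For $\gamma\in\Gamma_{n-1}$, put $\omega(\gamma)=e^{-M}$ if
$\abs\gamma\leq M^{2/\eps}$ and $\omega(\gamma)=e^M$ otherwise. Suppose that the
word (\ref{word}) is active at $x\in C$. By Lemma \ref{free}, each $\gamma_i$
is applied to a point of $C\cup X_n$. So (\ref{p}), (\ref{miss}) and (\ref{f})
give
\begin{equation}\label{prod}
\exp\phi^\psi_\gamma(x)\leq
p(\gamma_d)\prod_{i=1}^dq(k_i)\,\omega(\gamma_{i-1})\,p(\gamma_{i-1}).
\end{equation}
Since $p$ is rapidly decreasing, there is $\zeta>0$ independent of $M$ such that
$$\kappa:=\sum_{k\neq0}q(k)\sum_{\gamma\in\Gamma_{n-1}}\omega(\gamma)p(\gamma)
\leq Ke^{M/2}\bigl(e^{-M}+e^{M-\zeta M^2}\bigr).$$
This tends to $0$ as $M\to\infty$. The sum of the right side of (\ref{prod})
over all words with $d\geq1$ is at most
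$\frac\kappa{1-\kappa}\sum_\gamma p(\gamma)$. We fix $M$ so large that
$\kappa<1$ and that $(B_n)$ holds, along with the previous requirements.

For a general $x\in Y_n$ we may lose (\ref{miss}), but only for $\gamma_0$. So
(\ref{prod}) remains true after multiplying its right side by $e^{2M}$. Call
the result $p_n(\gamma)$. Multiply $q(k)$ by $\exp(\zeta'\abs k^\eps)$ and
$p(\gamma)$ by $\exp(\zeta'\abs\gamma^\eps)$. For small $\zeta'>0$, dominated
convergence shows that $p$ remains summable and $\kappa$ remains less than $1$.
By the subadditivity of $t\mapsto t^\eps$, the function $p_n$ is rapidly
decreasing. This proves $(A_n)$ and completes the proof of Proposition
\ref{ind}. \qed

\section{The change of coordinate}\label{coord}

Let $\psi=\lim\psi_n$, which belongs to every $\mathcal B_n$, and write
$\phi=\phi^\psi$. By $(D_n)$, there is a homeomorphism $c$ which equals $c_n$
on $w_nS_n$ for each $n$ and is the identity elsewhere. Put
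$\phi_c=\sum_n\phi_{c_n}$. By $(C_n)$ and (\ref{beta}), the functions
$\phi_a-\psi_0$, $\phi_b$ and $\phi_c$ are continuous and have finite cost.

\begin{lemma}\label{orbits}
The groups $\langle a,b,c\rangle$ and $\Gamma$ have the same orbits. The
closure of every orbit contains $\Gamma C$.
\end{lemma}

\begin{proof}
Clearly $c$ preserves each $\Gamma$-orbit. Conversely $c_nx\in\{x,cx\}$ for
all $x$, and $a,b,c_1,c_2,\dots$ generate $\Gamma$.

Every orbit has a point outside $A^-$, so its closure contains $\Gamma\alpha$.
The interval $f_naH_n=[x_5,x_6]$ meets $\Gamma\alpha$ by Lemma \ref{access}.
Hence every $H_n$ meets $\Gamma\alpha$. Every neighbourhood of a point of $C$
contains some $H_n$, so $C$ lies in the closure of $\Gamma\alpha$.
\end{proof}

Let $C_\gamma$ be the Borel set of points of $C$ at which $\gamma$ is active.
The sets $\gamma C_\gamma$ partition $\Gamma C$. By $(A_0)$ and the $(B_n)$,
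the measure
$$\sum_{\gamma\in\Gamma}\gamma_*\bigl(e^{\phi_\gamma}\,\nu|_{C_\gamma}\bigr)$$
is finite. Let $\mu$ be its normalization. It has no atoms. We claim that
\begin{equation}\label{RN}
\mu(sE)=\int_Ee^{\phi_s}\,d\mu
\end{equation}
for every Borel set $E$ and every $s\in\Gamma\cup\{c\}$. Let $s$ be one of the
letters $a,b,f_n$. Outside its domain, $s$ is the identity and $\phi_s=0$. If
$x\in C_\gamma$ and $\gamma x$ is in the domain of $s$, then
$x\in C_{s\gamma}$ and
$\phi_{s\gamma}(x)=\phi_s(\gamma x)+\phi_\gamma(x)$. This proves (\ref{RN}) for
the letters. It follows for all of $\Gamma$, in particular for the $c_n$, and
hence for $c$.

\begin{lemma}\label{orlicz}
For $s=a,b,c$, the measure $d\phi_s$ has a density $\rho$ with respect to
$\mu$, and $\int\abs\rho\log^\theta(e+\abs\rho)\,d\mu<\infty$.
\end{lemma}

\begin{proof}
The function $\Phi(t)=t\log^\theta(e+t)$ is convex and increasing, and the
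functions $\rho$ with $\int\Phi(\abs\rho)\,d\mu<\infty$ form a vector space.
On $C$ the measure $\mu$ is a constant multiple of $\nu$, so $d\psi_0$ has
bounded density. It remains to treat a function $\xi$ of finite cost.

We have $\abs{\phi_\gamma}\leq(L+1)\len\gamma$. By (\ref{RN}), the probability
measure $\nu_\gamma$ therefore has a density
$\rho_\gamma\leq Ke^{(L+1)\len\gamma}$, with $K$ independent of
$\gamma\in\Gamma$. Putting $\lambda_\gamma=(1+\len\gamma)^\theta$, we get
$$\int\Phi(\rho_\gamma/\lambda_\gamma)\,d\mu
\leq\lambda_\gamma^{-1}\log^\theta\bigl(e+Ke^{(L+1)\len\gamma}\bigr)\leq K' .$$
Now let $d\xi=\sum t_\gamma\nu_\gamma$, with
$t=\sum\abs{t_\gamma}\lambda_\gamma\in(0,\infty)$. Its density is
$\rho=\sum t_\gamma\rho_\gamma$, and $\abs\rho/t$ is bounded by a convex
combination of the functions $\rho_\gamma/\lambda_\gamma$. Hence
$\int\Phi(\abs\rho/t)\,d\mu\leq K'$.
\end{proof}

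\begin{proof}[Proof of Theorem \ref{main}]
The map $h(x)=\mu[0,x]$ is a continuous monotone map of degree one, with
$h_*\mu=\Leb$. It collapses exactly the $\mu$-null intervals. Let
$s\in\{a,b,c\}$. By (\ref{RN}) there is a homeomorphism $\bar s$ with
$\bar s\circ h=h\circ s$. By Lemma \ref{orlicz} we have
$\phi_s=\bar\phi_s\circ h$, where $\bar\phi_s$ is absolutely continuous and has
its derivative in $L\log^\theta L$. Formula (\ref{RN}) now reads
$D\bar s=\exp\bar\phi_s$. So
$G_0=\langle\bar a,\bar b,\bar c\rangle$ is contained in $\D_\theta$.

By Lemma \ref{orbits}, the orbits of $G_0$ are the images under $h$ of the
$\Gamma$-orbits, and the closure of each contains $h(\supp\mu)=S^1$. So $G_0$
is minimal. The set $Q$ of values which $h$ takes more than once is countable
and invariant. The set $h(C)\setminus Q$ meets each orbit at most once, and its
translates cover the conull set $h(\Gamma C)\setminus Q$. It is a measurable
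fundamental domain of $G_0$.

It remains to pass to two generators. Take a point $o\in h(R_1)$. Both $\bar b$
and $\bar c$ fix $o$ with derivative $1$. The lifts of $o$ cut the triple cover
of the circle into three arcs. Let $g$ act on these arcs as the identity,
$\bar b$ and $\bar c$ respectively, and let $\tilde a$ be a lift of $\bar a$.
Let $G$ be generated by $\tilde ag$ and the deck rotation of order three. After
rescaling, $G\subset\D_\theta$. The orbits of $G$ are the full preimages of the
orbits of $\langle\bar a,\bar a\bar b,\bar a\bar c\rangle=G_0$. So $G$ is
minimal, and the lift of $h(C)\setminus Q$ to one of the three half-open arcs
is a measurable fundamental domain of $G$.
\end{proof}

\section{Exceptional minimal sets, and the case $\theta=1$}\label{last}

Let $G$ be a countable group of $C^1$-diffeomorphisms, and let $F$ be a Borel
set which meets each orbit at most once. A diffeomorphism has only countably
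many fixed points with derivative different from $1$. So for almost every
$x\in F$, the formula $\ell(gx)=Dg(x)$ defines a function $\ell$ on the orbit
$Gx$. Split $GF$ into disjoint sets $g_iF_i$ with $F_i\subset F$ and change
variables on each. For every Borel function $\rho\geq0$ this gives
\begin{equation}\label{unfold}
\int_F\sum_{y\in Gx}\rho(y)\ell(y)\,dx=\int_{GF}\rho(y)\,dy .
\end{equation}

\begin{proof}[Proof of Theorem \ref{exc}]
Take $G$ and $F$ from Theorem \ref{main}. By (\ref{unfold}), the function
$\ell$ is summable on almost every orbit. Choose infinitely many such orbits,
and multiply $\ell$ by a positive constant on each so that the total sum is
finite. As in Denjoy's construction, replace each point $y$ of these orbits by
a closed interval of length $\ell(y)$. Let $\pi$ be the map from the new circle
to the old one which collapses these intervals, and let $\Lambda$ be the
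complement of their interiors. Then $\pi$ is monotone and Lipschitz, and it
carries the Lebesgue measure on $\Lambda$ to that of the old circle.

Extend each $g\in G$ affinely over the inserted intervals. Since
$\ell(gy)=Dg(y)\ell(y)$, the extension has derivative $Dg\circ\pi$. Its second
derivative is $D^2g\circ\pi$ almost everywhere on $\Lambda$ and $0$ elsewhere.
After rescaling, the extension belongs to $\D_\theta$.

The set $\Lambda$ is an invariant Cantor set of positive measure, and its gaps
form infinitely many orbits. A nonempty closed invariant subset of $\Lambda$
is mapped by $\pi$ onto the circle, because $G$ is minimal. So it contains all
the one-point fibers of $\pi$, and these are dense in $\Lambda$. Hence
$\Lambda$ is minimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $\mathcal S$ be a finite symmetric generating set of $G\subset\D_1$, and
suppose that $F$ is as above with $\Leb(F)>0$. Let $\rho$ be the uncentered
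Hardy--Littlewood maximal function of
$\sum_{s\in\mathcal S}\abs{D\log Ds}$. On the circle, the maximal function of
a function in $L\log L$ is integrable (Chapter I, \S5.2 of \cite{St}). By
(\ref{unfold}) there is a density point $x\in F$ such that
$$B=\sum_{y\in Gx}(1+\rho(y))\,\ell(y)<\infty .$$
Put $E_r=[x-r,x+r]$ and $r_0=1/(4B)$.

For $y\in Gx$, choose a shortest word $g_y$ with $g_yx=y$. Applied to $x$
letter by letter, it visits distinct points. The oscillation of $\log Ds$ on an
interval $E$ containing a point $y'$ is at most $\rho(y')\Leb(E)$. By induction
along the word, each of the maps $g=g_y$ and $g=sg_y$ $(s\in\mathcal S)$
satisfies
\begin{equation}\label{schwartz}
\abs{\log Dg(z)-\log\ell(gx)}\leq\sum_{y'\in Gx}\rho(y')\cdot2\ell(y')r_0
<\log2\qquad(z\in E_{r_0}).
\end{equation}
The elements $g_{sy}^{-1}sg_y$ generate the stabilizer of $x$. Enumerate them
as $k_1,k_2,\dots$. By (\ref{schwartz}), for $r\leq r_0/4$ each $k_i$ maps
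$E_r$ into $E_{4r}$ with derivative at least $1/4$.

Let $F_i$ be the set of points of $F$ which are moved by $k_i$ and by no
earlier $k_j$. Since $F$ meets each orbit at most once, the sets $k_iF_i$ are
disjoint from one another and from $F$. Hence
$$\sum_i\Leb(F_i\cap E_r)\leq4\Leb(E_{4r}\setminus F)=o(r)\qquad(r\to0).$$
So on both sides of $x$, arbitrarily close to it, there are points fixed by
every $k_i$. Two of them bound an open interval $V\subset E_{r_0/4}$ which is
invariant under the stabilizer of $x$. Every translate of $V$ is then of the
form $g_yV$. By (\ref{schwartz}), the nonempty invariant open set $GV$ has
measure at most $2B\Leb(V)<1$. Thus $G$ is not minimal.
\end{proof}

\end{document}
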